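\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\hopf}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}

\title{\textsc{Polynomial identities for Hopf bimodule cohomology and finiteness of the Krull dimension of finite tensor categories}}
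\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Yoneda algebra of a Hopf bimodule of finite rank, over any Hopf algebra with bijective antipode, satisfies a polynomial identity. We also prove that the Yoneda algebra of any object of a finite tensor category, in any characteristic, satisfies a polynomial identity and has Gelfand--Kirillov dimension less than the Loewy length of the category. In particular, the cohomology ring and the Gerstenhaber--Schack cohomology ring of every finite dimensional Hopf algebra have finite Krull dimension. No finite generation hypothesis is made.
\end{abstract}

\section{Introduction}

This paper concerns the size of the cohomology algebras of a Hopf algebra $H$, and how far they are from being commutative.

Taillefer \cite{T} identified the Gerstenhaber--Schack cohomology $\Hh^*_{GS}(M,N)$ with $\Ext^*_\hopf(M,N)$, where $\hopf$ is the category of Hopf bimodules. She proved that $\Hh_b^*(H,H)=\Ext^*_\hopf(H,H)$ is graded-commutative, and asked whether it is a Gerstenhaber algebra. That question is now well understood: the expected bracket is zero \cite{FS,He}, and the natural structure is that of a $3$-algebra \cite{Sho}. Much less is known about the algebras themselves. With coefficients they are no longer commutative, and even without coefficients graded-commutativity does not bound their dimension.

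For finite dimensional $H$ the expected answer is the conjecture of Etingof and Ostrik \cite{EO}. It says that every finite tensor category $\C$ is of \emph{finite type}: the algebra $\Ext^*_\C(\one,\one)$ is finitely generated, and each $\Ext^*_\C(\one,X)$ is a finitely generated module over it. This has been proved for finite group schemes \cite{FrS}, small quantum groups \cite{GK}, many pointed Hopf algebras \cite{MPSW,AAPW} and Drinfeld doubles of finite group schemes \cite{N}, among other families. See \cite{B2} for a recent account.

The conjecture has two basic ring-theoretic consequences. Each algebra $\Ext^*_\C(X,X)$ is finite over a commutative ring, so it satisfies a polynomial identity. It also has finite Gelfand--Kirillov dimension; the maximum of these dimensions is the Krull dimension of $\C$ studied by Negron and Plavnik \cite{NP}. We prove both consequences without assuming the conjecture.

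\begin{maintheorem}
Let $\C$ be a finite tensor category over an algebraically closed field of any characteristic, let $\ell$ be its Loewy length, and let $X$ be an object of $\C$. Then $\Ext^*_\C(X,X)$ satisfies a polynomial identity, and
$$\mathrm{GKdim}\ \Ext^*_\C(X,X)\leqslant \ell-1 .$$
\end{maintheorem}

The bound is sharp, and both assertions fail for general self-injective algebras (Example \ref{examples}). The theorem implies that $\Hh^*(H,k)$ and $\Hh^*_b(H,H)$ have finite Krull dimension for every finite dimensional Hopf algebra. It also implies that all objects of $\C$ have finite complexity as soon as the Yoneda algebra of the simple objects is finitely generated. The polynomial identity does not require $H$ to be finite dimensional: it holds for Hopf bimodules of rank $d$ over any Hopf algebra with bijective antipode, in degree $6d^2$. This extends the graded-commutativity theorem of \cite{T} to cohomology with coefficients.

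Our results fall short of the Etingof--Ostrik conjecture. We control finitely generated subalgebras of $\Ext^*_\C(X,X)$, and we do not bound the degrees in which new generators occur. Section \ref{remains} describes exactly what is missing.

Bounds by the Loewy length were previously obtained under finite generation hypotheses, by means of the ghost lemma \cite{R,BIKO,B1}. We use the same lemma, replacing the Noetherian hypothesis by a generic choice of parameters. The polynomial identity comes from comparing $n!$ with an exponential, an idea due to Regev \cite{Re}; Etingof and Penneys \cite{EP} use a comparison of this kind in braided categories. The two arguments are joined by Shirshov's height theorem and by the tensor product, which turns noncommuting classes into commuting chain maps.

The paper is arranged as follows. Section \ref{pi} proves the polynomial identity in a braided category, and applies it to Hopf bimodules and to finite tensor categories. Section \ref{ghost} bounds the number of algebraically independent commuting endomorphisms of a complex over a finite dimensional algebra. Section \ref{growth} proves the main theorem and draws its consequences. The last section returns to the conjecture.

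\section{Polynomial identities for the Yoneda product}\label{pi}

In this section $k$ is any field, until we reach finite tensor categories.

\subsection{Preliminaries}

Let $\A$ be a $k$-linear abelian monoidal category whose tensor product is exact in each variable. We suppress the associativity and unit constraints, write the Yoneda product as composition, and denote by $|f|$ the degree of a homogeneous class.

For $f\in\Ext^*(X,X')$ and $g\in\Ext^*(Y,Y')$, put
$$f\ot g=(f\ot\id_{Y'})\circ(\id_X\ot g)\in\Ext^*(X\ot Y,X'\ot Y').$$
This product is associative. The tensor product of complexes gives the usual sign rule
\begin{equation}\label{interchange}
(\id_{X'}\ot g)\circ(f\ot\id_Y)=(-1)^{|f||g|}f\ot g .
\end{equation}
Suppose that $\A$ has a braiding $c$. For each $Y$, the exact functors $-\ot Y$ and $Y\ot-$ are isomorphic via $c$, so $c\circ(f\ot\id)=(\id\ot f)\circ c$. Likewise $c\circ(\id\ot g)=(g\ot\id)\circ c$. Together with \eqref{interchange}, this gives
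\begin{equation}\label{braid}
c_{X',Y'}\circ(f\ot g)=(-1)^{|f||g|}(g\ot f)\circ c_{X,Y}.
\end{equation}

\begin{definition}
Let $A$ be an algebra in $\A$, with multiplication $m$. We denote by $\Hh^*(A)$ the graded algebra $\Ext^*_\A(\one,A)$ with product $fg=m\circ(f\ot g)$.
\end{definition}

If $X$ has a left dual $X^*$, we write $\ev:X^*\ot X\to\one$ and $\coev:\one\to X\ot X^*$. Then $X\ot X^*$ is an algebra with multiplication $\id\ot\ev\ot\id$.

\begin{lemma}\label{compare}
\begin{enumerate}
\item[(a)] If $X$ has a left dual, then $\Ext^*(X,X)\cong\Hh^*(X\ot X^*)$ as graded algebras.
\item[(b)] For any algebra $A$, the graded algebra $\Hh^*(A)$ embeds in $\Ext^*(A,A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The functors $-\ot X$ and $-\ot X^*$ are exact and adjoint, so $f\mapsto\tilde f=(f\ot\id)\circ\coev$ is bijective. The duality axiom gives $m\circ(\tilde f\ot\id_{X\ot X^*})=f\ot\id_{X^*}$. Hence $\tilde f\tilde g=(f\ot\id)\circ\tilde g=\widetilde{f\circ g}$.

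(b) The map $f\mapsto m\circ(f\ot\id_A)$ is multiplicative because $m$ is associative. Composing its value with the unit of $A$ recovers $f$, so it is injective.
\end{proof}

\subsection{Algebras in a braided category}

A \emph{multilinear identity of degree $n$} of an algebra is a relation
$$\sum_{\sigma\in S_n}\alpha_\sigma\, f_{\sigma(1)}\cdots f_{\sigma(n)}=0$$
valid for all $f_1,\dots,f_n$, with scalars $\alpha_\sigma$ not all zero.

\begin{proposition}\label{count}
Let $A$ be an algebra in a braided category $\A$ as above. Suppose that there is a real number $x\geqslant1$ such that $\dim\Hom(A^{\ot n},A)\leqslant x^{n+1}$ for all $n\geqslant 1$. Then $\Hh^*(A)$ satisfies a multilinear identity of degree $\lceil 6x\rceil$.
\end{proposition}

\begin{proof}
Let $n=\lceil6x\rceil$, and let $m_n:A^{\ot n}\to A$ be the iterated multiplication. Let $f_1,\dots,f_n\in\Hh^*(A)$ be homogeneous, and let $\pi\in(\mathbb Z/2)^n$ be the list of the parities of their degrees.

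Since $c_{\one,\one}=\id$, formula \eqref{braid} shows that braiding two adjacent factors of $A^{\ot n}$ exchanges the corresponding factors of $f_1\ot\cdots\ot f_n$, up to a sign determined by $\pi$. Fix an expression of each $\sigma\in S_n$ as a product of adjacent transpositions. We obtain automorphisms $b_\sigma$ of $A^{\ot n}$, independent of the $f_i$, and signs $\varepsilon(\sigma,\pi)$ such that
\begin{equation}\label{permuted}
f_{\sigma(1)}\cdots f_{\sigma(n)}=\varepsilon(\sigma,\pi)\ m_n\circ b_\sigma\circ(f_1\ot\cdots\ot f_n).
\end{equation}
Consider the linear map
$$kS_n\longrightarrow\bigoplus_{\pi\in(\mathbb Z/2)^n}\Hom(A^{\ot n},A),\qquad \sigma\longmapsto\big(\varepsilon(\sigma,\pi)\,m_n\circ b_\sigma\big)_\pi .$$
Its target has dimension at most $2^nx^{n+1}$. On the other hand $(3/e)^6>e^{1/2}$ and $e^{x/2}>x$, so
$$n!>(n/e)^n\geqslant(2x)^n(3/e)^n\geqslant(2x)^ne^{x/2}>2^nx^{n+1}.$$
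Thus the kernel contains a nonzero element $\sum\alpha_\sigma\sigma$. By \eqref{permuted}, the corresponding identity holds for all homogeneous $f_i$. By multilinearity it holds for all $f_i$.
\end{proof}

\subsection{Hopf bimodules}

Let $H$ be a Hopf algebra with bijective antipode. The tensor product $\ot_H$ on $\hopf$ is exact, since Hopf bimodules are free on each side. Taking coinvariants is a monoidal equivalence from $\hopf$ to the braided category of Yetter--Drinfeld modules over $H$ \cite{Sch}. The \emph{rank} of a Hopf bimodule is the dimension of its space of coinvariants, that is, its rank as a free $H$-module.

\begin{theorem}\label{hopfpi}
Let $H$ be any Hopf algebra with bijective antipode, and let $M$ be a Hopf bimodule of finite rank $d\geqslant 1$. Then the Yoneda algebra $\Hh^*_{GS}(M,M)\cong\Ext^*_\hopf(M,M)$ satisfies a multilinear identity of degree $6d^2$.
\end{theorem}

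\begin{proof}
Let $V$ be the Yetter--Drinfeld module corresponding to $M$. It is finite dimensional and the antipode is bijective, so it has a dual. The algebra $A=V\ot V^*$ has dimension $d^2$, whence $\dim\Hom(A^{\ot n},A)\leqslant(d^2)^{n+1}$. Apply Proposition \ref{count} and Lemma \ref{compare}(a).
\end{proof}

\subsection{Finite tensor categories}

From now on $k$ is algebraically closed. Let $\C$ be a finite tensor category over $k$; it need not be braided. We use the following facts from \cite{EO,EGNO}.

\begin{itemize}
\item The tensor product is exact, and the product of a projective object with any object is projective.
\item The Frobenius--Perron dimension is additive and multiplicative, and is at least $1$ on nonzero objects. Hence $\dim\Hom(U,V)\leqslant\FP(U)\FP(V)$.
\item The center $\Z(\C)$ is a braided finite tensor category. The forgetful functor $\Phi:\Z(\C)\to\C$ is exact and has an exact right adjoint $I$.
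\end{itemize}

\begin{theorem}\label{finitepi}
For every object $X$ of $\C$, the algebra $\Ext^*_\C(X,X)$ satisfies a multilinear identity.
\end{theorem}

\begin{proof}
We may assume $X\neq0$. Put $A=X\ot X^*$. As the right adjoint of a monoidal functor, $I$ is lax monoidal. So $B=I(A)$ is an algebra in $\Z(\C)$, and the counit $\epsilon:\Phi(B)\to A$ is a morphism of algebras. Since $\Phi$ and $I$ are exact, the map
$$\Ext^*_{\Z(\C)}(\one,B)\longrightarrow\Ext^*_\C(\one,A),\qquad f\longmapsto\epsilon\circ\Phi(f),$$
is bijective. It is multiplicative because $\Phi$ is monoidal and $\epsilon$ is a morphism of algebras. Thus $\Ext^*_\C(X,X)\cong\Hh^*(B)$ by Lemma \ref{compare}(a). Proposition \ref{count} applies to $B$ with $x=\FP(B)$.
\end{proof}

\section{Commuting endomorphisms of a complex}\label{ghost}

No tensor product occurs in this section. Let $\Lambda$ be a finite dimensional $k$-algebra with radical $J$. Its \emph{Loewy length} is the least $\ell$ such that $J^\ell=0$. For objects $Y,Y'$ of the bounded derived category of finite dimensional modules, we write $\Hom^*(Y,Y')=\bigoplus_{n\in\mathbb Z}\Hom(Y,Y'[n])$.

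\begin{proposition}\label{bound}
Let $F$ be a bounded above complex of finitely generated projective $\Lambda$-modules with bounded cohomology. Let $d>0$ be even, and let $x_0,\dots,x_r:F\to F[d]$ be chain maps which commute with each other. If their classes in $\Hom^*(F,F)$ are algebraically independent over $k$, then $r+1\leqslant\ell-1$.
\end{proposition}

The classes are not assumed to be central, and $\Hom^*(F,F)$ is not assumed to be finitely generated over them.

\begin{proof}
If $\ell=1$, then $\Hom^*(F,F)$ is finite dimensional and the hypothesis cannot hold. So let $\ell\geqslant2$.

We begin by choosing generic parameters. Let $K=k(t_1,\dots,t_r)$ be a field of rational functions; a subscript $K$ denotes extension of scalars. Put $R=k[x_0,\dots,x_r]$ and
$$y_j=x_j-t_jx_0\in R_K\qquad(1\leqslant j\leqslant r).$$
Let $U$ be the set of nonzero homogeneous elements of $R$. Their coefficients lie in $k$, not just in $K$.

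\begin{lemma}\label{generic}
Let $N$ be any graded $R$-module, and put $N'=U^{-1}N_K$. Then $y_j$ acts injectively on $N'/(y_1,\dots,y_{j-1})N'$ for every $j$. If a homogeneous element $\nu\in N$ is killed by no element of $U$, then $\nu\notin(y_1,\dots,y_r)N'$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Every nonzero homogeneous element of $U^{-1}R$ is invertible. Hence $U^{-1}N$ is a free graded $U^{-1}R$-module, and $\nu$ belongs to a basis. Therefore $N'$ is free over $U^{-1}R_K$, with $\nu$ in a basis, and it suffices to treat $N=R$ and $\nu=1$.

The $y_j$ form a regular sequence in $R_K$, with quotient $K[x_0]$, and localization preserves injectivity. An element $u\in U$ maps to $u(1,t_1,\dots,t_r)$ times a power of $x_0$, which is nonzero. So the localized quotient is nonzero.
\end{proof}

Define complexes of $\Lambda_K$-modules by $F_0=F_K$ and
$$F_j=\mathrm{cone}\big(y_j:F_{j-1}[-d]\to F_{j-1}\big).$$
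The $x_i$ commute as chain maps and have even degree. So $R_K$ acts on each $F_j$ by chain maps, and there are triangles of $R_K$-linear maps
\begin{equation}\label{triangle}
F_{j-1}[-d]\xrightarrow{\ y_j\ }F_{j-1}\longrightarrow F_j\xrightarrow{\ \delta_j\ }F_{j-1}[1-d].
\end{equation}
Each $F_j$ is an object of $D^b(\Lambda_K)$. Let $\delta=\delta_1\circ\cdots\circ\delta_r\in\Hom^*(F_r,F_0)$.

\begin{lemma}\label{nonzero}
For every $u\in U$ we have $u\circ\delta\neq0$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $R$ act on $N=\Hom^*(F,F)$ by precomposition. Let $R_K$ act on $\Hom^*(F_j,F_0)$ in the same way, and put $N_j=U^{-1}\Hom^*(F_j,F_0)$. Then $N_0=U^{-1}N_K$.

We claim that precomposition with $\delta_1\circ\cdots\circ\delta_j$ identifies $N_0/(y_1,\dots,y_j)N_0$ with $N_j$, up to a shift of degrees. Assume this for $j-1$. By Lemma \ref{generic}, $y_j$ is injective on $N_{j-1}$. The localized long exact sequence of \eqref{triangle} then shows that $\delta_j^*:N_{j-1}\to N_j$ is onto, with kernel $y_jN_{j-1}$. This proves the claim.

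Since the $x_i$ are algebraically independent, the element $u\in N$ is killed by no element of $U$. By Lemma \ref{generic} it is nonzero in $N_0/(y_1,\dots,y_r)N_0$. So its image $u\circ\delta$ in $N_r$ is nonzero.
\end{proof}

We now let $R_K$ act by postcomposition, and consider the contravariant cohomological functors
$$\mathcal F_j(Y)=U^{-1}\Hom^*(Y,F_j)$$
on $D^b(\Lambda_K)$. The map $\delta_j$ induces a natural transformation $\theta_j:\mathcal F_j\to\mathcal F_{j-1}$.

\begin{lemma}\label{vanish}
If $r\geqslant\ell-1$, then $\theta_1\circ\cdots\circ\theta_r$ vanishes on every object of $D^b(\Lambda_K)$.
\end{lemma}

\begin{proof}[Proof of Lemma]
Let $G=\Lambda/J$. It is a product of matrix algebras, so $G_K$ is semisimple and $J_K$ is the radical of $\Lambda_K$. We have $\mathcal F_0(G_K)=U^{-1}\Hom^*(G,F)_K$. Lemma \ref{generic} and the triangles \eqref{triangle} show by induction on $j$ that $y_j$ is injective on $\mathcal F_{j-1}(G_K)$ and that
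$$\mathcal F_j(G_K)\cong\mathcal F_0(G_K)/(y_1,\dots,y_j)\mathcal F_0(G_K).$$
The image of $\theta_j$ is the kernel of $y_j$. Hence $\theta_j$ vanishes on $G_K$, and so on every semisimple $\Lambda_K$-module.

Next we show, by induction on $s$, that a composite of $s$ consecutive $\theta_j$ vanishes on any module $Y$ killed by $J^s$. Let $Y'=J^{s-1}Y$, which is semisimple, and let $h\in\mathcal F_j(Y)$. The restriction of $\theta_j(h)$ to $Y'$ is zero. So $\theta_j(h)$ comes from $\mathcal F_{j-1}(Y/Y')$, where the remaining $s-1$ transformations kill it.

If $Q$ is a perfect complex, then $\Hom^*(Q,F_j)$ is nonzero in only finitely many degrees. Since $x_0\in U$ has positive degree, $\mathcal F_j(Q)=0$.

Finally, let $Y$ be any object of $D^b(\Lambda_K)$. Truncate a minimal projective resolution of $Y$ in a sufficiently negative degree. This gives a triangle $Q\to Y\to\Omega[n]\to Q[1]$ with $Q$ perfect, in which $\Omega$ is a submodule of the radical of a projective module. Thus $J^{\ell-1}\Omega=0$. The map $Y\to\Omega[n]$ induces isomorphisms on all the $\mathcal F_j$, compatible with the $\theta_j$. The lemma follows.
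\end{proof}

Suppose that $r\geqslant\ell-1$. Apply Lemma \ref{vanish} to the identity map of $Y=F_r$. It says that $\delta$ is zero in $U^{-1}\Hom^*(F_r,F_0)$, that is, $u\circ\delta=0$ for some $u\in U$. This contradicts Lemma \ref{nonzero}. Hence $r\leqslant\ell-2$.
\end{proof}

\section{Growth of Yoneda algebras in a finite tensor category}\label{growth}

Let $\C$ be a finite tensor category. As an abelian category it is the category of finite dimensional modules over a finite dimensional algebra $\Lambda$. The Loewy length $\ell$ of $\Lambda$ depends only on $\C$. If $\ell=1$, there are no extensions in positive degree and everything below is trivial. So we assume $\ell\geqslant2$.

\subsection{The main theorem}

We need the following theorem of Shirshov \cite{Shi}; see also \cite{KKR}.

\begin{theorem}[Height theorem]\label{height}
Let $E$ be an algebra over a field, generated by a finite set, and satisfying a multilinear identity of degree $n$. Let $W$ be the finite set of products of at most $n$ generators, including the empty product. Then there is an integer $h\geqslant 1$ such that $E$ is spanned by the elements
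$$w_1^{a_1}\cdots w_h^{a_h},\qquad w_i\in W,\ a_i\geqslant0 .$$
\end{theorem}

The integer $h$ grows with the number of generators, so this theorem alone gives no uniform bound on growth. The next lemma supplies one.

\begin{lemma}\label{pattern}
Let $X\in\C$ and let $d>0$ be even. Let $z_1,\dots,z_h\in\Ext^d_\C(X,X)$, and let $v_1,\dots,v_h\in\Ext^*_\C(X,X)$ be homogeneous. There is a constant $C$ such that, for all $j\geqslant0$, the elements
$$z_1^{a_1}v_1\,z_2^{a_2}v_2\cdots z_h^{a_h}v_h,\qquad a_1+\cdots+a_h=j,$$
span a space of dimension at most $C(j+1)^{\ell-2}$.
\end{lemma}

\begin{proof}
Consider the object
$$Y=X\ot X^*\ot X\ot\cdots\ot X^*\ot X,$$
with $h$ factors $X$ and $h-1$ factors $X^*$. Let $P$ be a projective resolution of $X$ in $\C$. Then
$$F=P\ot X^*\ot P\ot\cdots\ot X^*\ot P$$
is a projective resolution of $Y$ in $\C$. Represent $z_i$ by a chain map $P\to P[d]$, and let $x_i:F\to F[d]$ be this map acting on the $i$-th copy of $P$. The $x_i$ act on different factors and have even degree, so they commute as chain maps.

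Let $\bar R$ be the commutative graded subalgebra of $\Ext^*_\C(Y,Y)$ generated by their classes. Its Krull dimension is the largest size of an algebraically independent subset of these classes. By Proposition \ref{bound}, this is at most $\ell-1$. As $\bar R$ is generated by finitely many elements of degree $d$, there is a constant $C$ with
$$\dim\bar R^{\,jd}\leqslant C(j+1)^{\ell-2}\qquad(j\geqslant0).$$

We may write $Y$ both as $(X\ot X^*)^{\ot(h-1)}\ot X$ and as $X\ot(X^*\ot X)^{\ot(h-1)}$. Define a linear map $\Theta:\Ext^*_\C(Y,Y)\to\Ext^*_\C(X,X)$ by
$$\Theta(\xi)=\big(\id_X\ot\ev^{\ot(h-1)}\big)\circ\xi\circ\big(\coev^{\ot(h-1)}\ot\id_X\big).$$
Evaluation and coevaluation have degree zero. So the duality axiom gives
$$\Theta(f_1\ot\id_{X^*}\ot f_2\ot\cdots\ot\id_{X^*}\ot f_h)=f_1f_2\cdots f_h$$
for all $f_i\in\Ext^*_\C(X,X)$. Put $v=v_1\ot\id_{X^*}\ot\cdots\ot\id_{X^*}\ot v_h$. Since the $z_i$ have even degree, \eqref{interchange} introduces no signs, and
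$$z_1^{a_1}v_1\cdots z_h^{a_h}v_h=\Theta\big(x_1^{a_1}\cdots x_h^{a_h}\circ v\big).$$
The space in the statement is therefore the image of $\bar R^{\,jd}$ under a linear map.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be an object of $\C$. Then $\Ext^*_\C(X,X)$ satisfies a polynomial identity. For each subalgebra $E$ generated by finitely many homogeneous elements, there is a constant $C$ such that
$$\dim E^n\leqslant C\,n^{\ell-2}\qquad(n\geqslant1),$$
where $E^n$ is the component of degree $n$. In particular, $\mathrm{GKdim}\,\Ext^*_\C(X,X)\leqslant\ell-1$.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{finitepi}. It allows us to apply Theorem \ref{height} to $E$; let $W$ and $h$ be as there. Choose an even $d>0$ divisible by the degrees of all elements of $W$ of positive degree.

If $w\in W$ has positive degree, put $z=w^{d/|w|}$. Every power of $w$ has the form $z^aw^b$ with $0\leqslant b<d$. If $w$ has degree zero, its powers lie in the finite dimensional algebra $\End_\C(X)$, so they are linear combinations of a fixed finite basis. In this case we take $z=0$, with exponent $a=0$.

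It follows that $E$ is contained in the span of finitely many families
$$\{z_1^{a_1}v_1\cdots z_h^{a_h}v_h\mid a_1,\dots,a_h\geqslant0\}$$
of the kind considered in Lemma \ref{pattern}. Within one family, the elements of degree $n$ are those for which $d\sum a_i=n-\sum|v_i|$. The lemma now gives the bound on $\dim E^n$.

The Gelfand--Kirillov dimension of an algebra is the supremum of those of its finitely generated subalgebras, and each of these lies in some $E$ as above. Products of at most $n$ generators of $E$ have degree at most a constant times $n$. So they span a space of dimension $O(n^{\ell-1})$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{algebras}
The conclusions of Theorem \ref{main} hold for $\Hh^*(A)$, for every algebra $A$ in $\C$. They also hold for $\Ext^*_{\mathcal M}(M,M)$, for every object $M$ of an exact module category $\mathcal M$ over $\C$.
\end{corollary}

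\begin{proof}
The conclusions pass to graded subalgebras, so the first assertion follows from Lemma \ref{compare}(b). For the second, the functor $-\ot M:\C\to\mathcal M$ is exact. Its right adjoint $\underline{\Hom}(M,-)$ is also exact, because $\mathcal M$ is an exact module category \cite{EO}. As in Lemma \ref{compare}(a), the adjunction identifies $\Ext^*_{\mathcal M}(M,M)$ with $\Hh^*(\underline{\Hom}(M,M))$.
\end{proof}

The Krull dimension of a graded-commutative algebra is by definition that of its even part.

\begin{corollary}\label{krull}
The algebra $\Ext^*_\C(\one,\one)$ has Krull dimension at most $\ell-1$. In particular, let $H$ be a finite dimensional Hopf algebra, and let $\ell(H)$ and $\ell(D(H))$ be the Loewy lengths of $H$ and of its Drinfeld double. Then
$$\mathrm{Kdim}\,\Hh^*(H,k)\leqslant\ell(H)-1,\qquad \mathrm{Kdim}\,\Hh^*_b(H,H)\leqslant\ell(D(H))-1 .$$
\end{corollary}

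\begin{proof}
A strict chain of prime ideals in a commutative algebra stays strict after intersection with a suitable finitely generated subalgebra. For a finitely generated commutative algebra, the Krull and Gelfand--Kirillov dimensions coincide. The first assertion therefore follows from Theorem \ref{main}. Apply it to the modules over $H$ and over $D(H)$, using the isomorphism $\Hh_b^*(H,H)\cong\Ext^*_{D(H)}(k,k)$ of \cite{T}.
\end{proof}

Let $G$ be the direct sum of the simple objects of $\C$, one from each isomorphism class.

\begin{corollary}\label{complexity}
Suppose that the algebra $\Ext^*_\C(G,G)$ is finitely generated; this holds, for instance, if $\Lambda$ is Koszul. Then $\dim\Ext^n_\C(X,Y)=O(n^{\ell-2})$ for all objects $X$ and $Y$. Thus every object has complexity at most $\ell-1$.
\end{corollary}

\begin{proof}
Theorem \ref{main} gives the bound for simple $X$ and $Y$. The general case follows from the long exact sequences, by induction on the lengths.
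\end{proof}

\begin{example}\label{examples}
The bound $\ell-1$ is attained in every characteristic. In characteristic different from $2$, take $H=\bigwedge V\rtimes k[\mathbb Z/2]$. It has Loewy length $\dim V+1$, and its cohomology is the even part of the symmetric algebra of $V^*$. In characteristic $2$, the group algebra of $(\mathbb Z/2)^r$ has Loewy length $r+1$, and its cohomology is a polynomial ring in $r$ variables.

Neither assertion of the theorem holds for all self-injective algebras. Let $q\in k^\times$ be of infinite order. The Yoneda algebra of the simple module over
$$k\langle a,b\rangle/(a^2,\ b^2,\ ab+qba)$$
is a quantum plane with parameter of infinite order, which satisfies no polynomial identity. For $r\geqslant3$, the Yoneda algebra of the simple module over
$$k[a_1,\dots,a_r]/(a_ia_j,\ a_i^2-a_j^2\mid i\neq j)$$
is $k\langle y_1,\dots,y_r\rangle/(\sum y_i^2)$, which has exponential growth. By Theorem \ref{main}, neither algebra is Morita equivalent to a block of a finite dimensional Hopf algebra.
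\end{example}

\begin{remark}
Theorem \ref{hopfpi} holds in infinite dimension, but Corollary \ref{krull} does not. For a group $\Gamma$ one has $\Hh^*_b(k\Gamma,k\Gamma)\cong\Hh^*(\Gamma,k)$. If $k$ has characteristic $2$ and $\Gamma$ is an infinite elementary abelian $2$-group, this ring has infinite Krull dimension.
\end{remark}

\section{The finite generation conjecture}\label{remains}

The polynomial identity also reduces the Etingof--Ostrik conjecture to two explicit conditions. Let $E=\Ext^*_\C(G,G)$, and let $\Hh^{ev}$ be the even part of $\Ext^*_\C(\one,\one)$. By \eqref{interchange}, the map $\zeta\mapsto\zeta\ot\id_G$ sends $\Hh^{ev}$ into the center of $E$. Let $n$ be the degree of a multilinear identity of $E$. By the proof of Theorem \ref{finitepi}, we may take $n=\lceil6\,\FP\, I(G\ot G^*)\rceil$.

\begin{proposition}
The category $\C$ is of finite type if and only if both of the following conditions hold.
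\begin{enumerate}
\item[(1)] The algebra $E$ is generated by a finite set of homogeneous elements.
\item[(2)] For one such set, each product of at most $n$ generators is integral over $\Hh^{ev}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\C$ is of finite type, then $E\cong\Ext^*_\C(\one,G\ot G^*)$ is a finite module over the finitely generated commutative algebra $\Hh^{ev}$. Both conditions follow.

Conversely, choose a monic equation for each of the finitely many products in (2). Let $R\subseteq\Hh^{ev}$ be the subalgebra generated by the homogeneous components of their coefficients. It is finitely generated and acts centrally on $E$. By Theorem \ref{height}, $E$ is a finite $R$-module.

For each simple object $S$, the module $\Ext^*_\C(\one,S)$ is a direct summand of $E$, so it is finite over $R$. Since $R$ is Noetherian, induction on the length shows that $\Ext^*_\C(\one,X)$ is finite over $R$ for every $X$. Taking $X=\one$ shows that $\Ext^*_\C(\one,\one)$ is a finitely generated algebra.
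\end{proof}

We have proved neither condition in general. Condition (1) alone already yields the polynomial growth predicted by the conjecture, by Corollary \ref{complexity}. Without it, the constant in Theorem \ref{main} depends on the chosen subalgebra, and our argument does not bound the growth of the whole of $E$. What the theorem does show is that superpolynomial growth of cohomology in a finite tensor category could only come from infinitely many generators: every finitely generated part of a Yoneda algebra grows at most like $n^{\ell-2}$.

\end{document}
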